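\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[a4paper,margin=2.8cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Sharp fractal uncertainty principles over $\mathbb Q_p^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a fractal uncertainty principle over $\Q_p^d$ for a set porous on
$k$-planes and a set porous on $l$-planes, in the optimal range $k+l\le d+1$.
In dimension one, we show that the best exponent for $\nu$-porous sets is doubly
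exponentially small in $1/\nu$.
\end{abstract}

\maketitle

\section{Introduction}

A fractal uncertainty principle prevents a function and its Fourier transform
from both living on sets with holes at every scale. Bourgain and
Dyatlov~\cite{BD} proved such a principle for porous subsets of $\mathbb R$; its
applications are surveyed in~\cite{Dy}. Cohen~\cite{CoP} asked whether it
survives over $\Q_p$, where the unique continuation used in their proof is not
available. Badalucco and Franchi~\cite{BF} showed that it does, and they report
an independent proof by Shi.

We give $\Q_p^d$ the maximum norm, write $B(x,r)$ for closed balls, and put
$B_r=B(0,r)$. Haar measure gives mass one to $B_1=\Z_p^d$, and
$\widehat f(\xi)=\int\chi(-x\cdot\xi)f(x)\,dx$, where $\chi$ is the standard
additive character with kernel $\Z_p$.

\begin{defn}
Let $1\le k\le d$. A set $E\subset\Q_p^d$ is $\nu$-porous on $k$-planes from
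scales $\alpha_0$ to $\alpha_1$ if, for every affine $k$-plane $\Pi$, every
$x\in\Pi$ and every $R\in p^{\Z}\cap(\alpha_0,\alpha_1)$, there is
$y\in\Pi\cap B(x,R)$ with $B(y,\nu R)\cap E=\varnothing$.
\end{defn}

The condition becomes stronger as $k$ decreases. For $k=d$ it is ordinary
porosity, and for $k=1$ it is the porosity on lines introduced in~\cite{CoH}.

\begin{thm}[Badalucco--Franchi]\label{thm:BF}
For $0<\nu<1$ there are $C,\beta>0$, depending on $p$ and $\nu$, with the
following property. Let $d=1$ and $h=p^{-n}$, $n\ge1$. If $X\subset B_1$ is
$\nu$-porous from scales $h$ to $1$ and $Y\subset B_{1/h}$ is $\nu$-porous from
scales $1$ to $1/h$, then
\begin{equation}\label{eq:fup}
\supp\widehat f\subset Y\quad\Longrightarrow\quad
\|\one_Xf\|_{L^2}\le Ch^\beta\|f\|_{L^2}.
\end{equation}
\end{thm}

In higher dimensions, a subspace and its annihilator show that ordinary porosity
is not enough. Over $\mathbb R^d$, Cohen~\cite{CoH} proved the principle when one
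set is porous and the other is porous on lines. For self-similar discrete Cantor
sets, orthogonal subspaces are the only obstruction, by work of Cohen~\cite{CoD}
in the plane and of Li and Zhang~\cite{LZ} in general. The latter paper lists as
open the problem of treating general sets under symmetric hypotheses.

We extend Theorem~\ref{thm:BF} to all dimensions and find exactly which pairs of
porosity conditions suffice.

\begin{thm}[Fractal uncertainty over $\Q_p^d$]\label{thm:main}
Let $1\le k,l\le d$, $0<\nu<1$ and $h=p^{-n}$, $n\ge1$. Let $X\subset B_1$ be
$\nu$-porous on $l$-planes from scales $h$ to $1$, and let $Y\subset B_{1/h}$ be
$\nu$-porous on $k$-planes from scales $1$ to $1/h$. If $k+l\le d+1$, then
\eqref{eq:fup} holds with
$$
C=2,\qquad \beta=\exp\bigl(-\exp(C_{p,d}\,\nu^{-4d})\bigr).
$$
If $k+l\ge d+2$ and $\nu\le1/p$, then for every $h$ there are such sets and a
non-zero $f$ with $\supp f\subset X$ and $\supp\widehat f\subset Y$.
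\end{thm}

The case $(k,l)=(1,d)$ is the $p$-adic form of Cohen's theorem. When
$k,l\ge2$, both sets may contain lines. For example, any two subsets of $\Q_p^3$
that are porous on $2$-planes are covered. We know of no real analogue of these
cases.

The proof in~\cite{BF} gives no rate for $\beta$. Over the reals there are
explicit exponents~\cite{JZ,JZZ}, and the one in~\cite{JZZ} is triply
exponentially small in $1/\nu$. In the other direction, Dyatlov and
Jin~\cite{DJ} found discrete Cantor sets whose exponent is exponentially small in
a power of the base. Over $\Q_p$ we determine the true order.

\begin{thm}[The best exponent]\label{thm:sharp}
Let $\beta_*(p,\nu)$ be the supremum of the exponents allowed in
Theorem~\ref{thm:BF}. There are $c_p,C_p>0$ such that, for all sufficiently small
$\nu$,
$$
\exp\bigl(-\exp(C_p/\nu)\bigr)\le\beta_*(p,\nu)\le\exp\bigl(-\exp(c_p/\nu)\bigr).
$$
In dimension $d$ the exponent is at most $d\exp(-\exp(c_p/\nu))$, even if both
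sets are porous on lines.
\end{thm}

Two questions remain. For $d\ge2$ we do not determine the correct power of
$1/\nu$, which lies between $1$ and $4d$. Also, our hypotheses involve the
dimensions of the planes and not their directions, so we do not obtain an
analogue of the orthogonality criterion of~\cite{CoD,LZ}.

As in~\cite{BF}, we pass through a finite problem. Put $G_n=(\Z/p^n\Z)^d$ and
$e(t)=\exp(2\pi it)$, and let
$$
\F_nf(\xi)=p^{-nd/2}\sum_{x\in G_n}f(x)e(-x\cdot\xi/p^n).
$$
A ball of level $j$ in $G_n$ is a coset $B_j(x)=x+p^jG_n$.

\begin{defn}
A set $E\subset G_n$ is $L$-porous on $k$-planes if, whenever $0\le j\le n-L$,
$x\in G_n$, and $u_1,\dots,u_k\in\Z^d$ are linearly independent modulo $p$, there
is $y\in x+p^j(\Z u_1+\dots+\Z u_k)$ with $B_{j+L}(y)\cap E=\varnothing$. For
$d=1$ we say simply $L$-porous.
\end{defn}

Let $R_n$ be the maximum of $\|\one_Y\F_n\one_X\|_{2\to2}$ over all $X\subset G_n$
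that are $L$-porous on $l$-planes and all $Y\subset G_n$ that are $L$-porous on
$k$-planes.

\begin{thm}[Finite fractal uncertainty principle]\label{thm:finite}
Let $k+l\le d+1$ and $L\ge1$. Put $K=23p^L$ if $d=1$, and
$K=20d(100Lp^{Ld})^3$ if $d\ge2$. Then, for all $n\ge1$,
$$
R_n\le2p^{-\beta n},\qquad\beta=\exp(-p^{3dK}).
$$
\end{thm}

\begin{thm}[Finite examples]\label{thm:examples}
Let $d=1$ and $p^L\ge10^5$. Then, for all sufficiently large $n$,
$$
R_n\ge\tfrac12p^{-\beta'n},\qquad\beta'=\exp(-p^{p^L/250}).
$$
\end{thm}

We now outline the proofs. Submultiplicativity, which we take from~\cite{BF,DJ},
reduces Theorem~\ref{thm:finite} to showing that no function on $G_K$ is
supported on $X$ with transform supported on $Y$. We may assume that such a
function takes cyclotomic values, and we measure these $p$-adically. The use of
the prime above $p$ goes back to Chebotar\"ev's theorem; see~\cite{Tao,OSW}. Our
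main step, Proposition~\ref{prop:interp}, says that recovering the coefficients
of an exponential sum from its values loses less than $(k-\frac12)K$ in valuation
when the frequencies are porous on $k$-planes. Recovering them in both directions
must lose at least $dK$, which is impossible when $k+l\le d+1$.

In dimension one this proposition follows from Lagrange interpolation. In general
we prove it by potential theory on a $p$-adic polydisc. The inspiration is
Cohen's construction of plurisubharmonic weights~\cite{CoH}, with the
Brian\c con--Skoda theorem taking the place of H\"ormander's estimates. The
examples come from a dimension count, which is a simple case of the quantum
Lov\'asz local lemma of Ambainis, Kempe and Sattath~\cite{AKS}.

\subsection*{Statement of AI use}
The results and text of this paper were produced by an AI system.

\section{Reduction to the finite fractal uncertainty principle}

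Part (a) below is the reduction of~\cite[Section~2]{BF}, carried out in dimension
$d$.

\begin{prop}\label{prop:reduction}
\textup{(a)} If $p^{1-L}\le\nu<1$, the sets $X,Y$ are as in
Theorem~\ref{thm:main}, and $\supp\widehat f\subset Y$, then
$\|\one_Xf\|_2\le R_n\|f\|_2$.

\textup{(b)} If $d=1$ and $\nu\le p^{-L}$, there are such $X,Y$ and $f\ne0$ with
$\|\one_Xf\|_2=p^{-1}R_n\|f\|_2$.
\end{prop}

\begin{proof}
(a) Let $X_n,Y_n$ be the images of $X$ and $p^nY$ in $B_1/B_h=G_n$. Given
$j\le n-L$ and $u_1,\dots,u_l$, apply the porosity of $X$ to a plane parallel to
their span, with $R=p^{-\max(j,1)}$. This scale is allowed because $L\ge2$. Since
$\nu R\ge p^{-j-L}\ge h$, the resulting hole contains a ball of level $j+L$ that
misses $X_n$. Thus $X_n$ is $L$-porous on $l$-planes, and likewise $Y_n$ is
$L$-porous on $k$-planes.

Put $g=\one_{B_1}f$. Then $\widehat g=\one_{B_1}*\widehat f$ is supported in
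$Y+B_1\subset B_{1/h}$, so $g$ is constant on cosets of $B_h$. The function
$\tilde g(x+B_h)=p^{-nd/2}g(x)$ on $G_n$ has the same norm as $g$, and
$\F_n\tilde g(b)=\widehat g(p^{-n}b)$ is supported in $Y_n$. Hence
$$
\|\one_Xf\|_2\le\|\one_{X_n}\F_n^*\one_{Y_n}\F_n\tilde g\|_2\le R_n\|f\|_2.
$$

(b) Choose $L$-porous sets $X_n,Y_n$ and a unit vector $u$ supported on $Y_n$
with $\|\one_{X_n}\F_n^*u\|_2=R_n$. Using integer representatives, put
$$
X=X_n+B_{h/p},\qquad Y=p^{-n}Y_n+B_{1/p},\qquad
\widehat f=\sum_{b\in Y_n}u(b)\one_{p^{-n}b+B_{1/p}}.
$$
A ball of radius $p^{-j}>h$ contains a ball of radius $p^{-j-L}$ missing $X$. For
$j\le n-L$ this is the porosity of $X_n$. For larger $j$ it holds because every
ball of radius $h$ contains one of radius $h/p$ missing $X$. The same applies to
$p^nY$. Finally, $\|f\|_2^2=p^{-1}$ and $f=p^{n/2-1}\F_n^*u$ on $B_1$, so
$\|\one_Xf\|_2^2=p^{-3}R_n^2$.
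\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sharp} from
Theorems~\ref{thm:finite} and~\ref{thm:examples}]
Take the least $L$ with $p^{1-L}\le\nu$, so that $p^L\le p^2/\nu$. Part (a) and
Theorem~\ref{thm:finite} give the estimate in Theorem~\ref{thm:main} and the
lower bound in Theorem~\ref{thm:sharp}.

Next take the largest $L$ with $\nu\le p^{-L}$, so that $p^L>1/(p\nu)$. Part (b)
and Theorem~\ref{thm:examples} give the upper bound. In dimension $d$, use $X^d$,
$Y^d$ and $f^{\otimes d}$. These product sets are $\nu$-porous on lines, because
every unit vector has a coordinate of absolute value one.

If $k+l\ge d+2$, take
$$
X=\Z_p^{l-1}\times(p^n\Z_p)^{d-l+1},\qquad
Y=\Z_p^{l-1}\times(p^{-n}\Z_p)^{d-l+1},\qquad f=\one_X.
$$
Then $\supp\widehat f=Y$. Every $l$-dimensional subspace contains a unit vector
$u$ whose first $l-1$ coordinates vanish. If $|t|_p=R>h$, at most one of the
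balls of radius $R/p$ about $x$ and $x+tu$ meets $X$. So $X$ is $p^{-1}$-porous
on $l$-planes. The same argument, with the last $d-l+1<k$ coordinates, applies to
$Y$.
\end{proof}

\section{Proof of Theorem~\ref{thm:finite}}

Let $N=p^K$ and $\zeta=e(1/N)$. Let $v$ be the valuation on $\Q(\zeta)$ with
$v(p)=1$, and put
$$
\rho_i=\frac{p^{i+1-K}}{p-1},\qquad c_0=\frac p{p-1}.
$$
The element $\pi=\zeta-1$ is a uniformizer, and $v(\zeta^b-1)=\rho_i$ if $p^i$
exactly divides $b$ and $i<K$. Note that $N\rho_0=c_0\le2$ and
$\rho_i-\rho_{i-1}=p^i/N$.

\subsection{Separating high and low digits}

\begin{lem}\label{lem:submult}
For $n_1,n_2\ge1$ we have $R_{n_1+n_2}\le R_{n_1}R_{n_2}$.
\end{lem}

\begin{proof}
We follow~\cite{BF}. Let $n=n_1+n_2$, write $x=a+p^{n_1}b$ and
$\xi=\eta+p^{n_2}c$ by splitting the digits, and put $f_a(b)=f(a+p^{n_1}b)$. Then
\begin{equation}\label{eq:factor}
\F_nf(\eta+p^{n_2}c)
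=\F_{n_1}\bigl[a\mapsto e(-a\cdot\eta/p^n)\,\F_{n_2}f_a(\eta)\bigr](c).
\end{equation}
The projection of $X$ to $G_{n_1}$ inherits the porosity of $X$ from the levels
$j\le n_1-L$, and each fibre $\{b:a+p^{n_1}b\in X\}$ inherits it from the levels
$j\ge n_1$. The same holds for the projection $Y'$ of $Y$ to $G_{n_2}$ and for
the fibres of $Y$. If $f$ is supported on $X$, the function in brackets is
supported on the projection of $X$. Therefore
\[
\|\one_Y\F_nf\|_2^2\le R_{n_1}^2\sum_a\sum_{\eta\in Y'}|\F_{n_2}f_a(\eta)|^2
\le R_{n_1}^2R_{n_2}^2\|f\|_2^2.\qedhere
\]
\end{proof}

\subsection{An interpolation estimate}

\begin{prop}\label{prop:interp}
Let $K$ be as in Theorem~\ref{thm:finite}, and let $Y\subset G_K$ be $L$-porous
on $k$-planes. If $f(x)=\sum_{\xi\in Y}c_\xi\zeta^{x\cdot\xi}$ with
$c_\xi\in\Q(\zeta)$ not all zero, then
$$
\min_\xi v(c_\xi)>\min_xv(f(x))-(k-\tfrac12)K.
$$
\end{prop}

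We prove this here for $d=1$, and in Section~\ref{sec:interp} for $d\ge2$.

\begin{lem}\label{lem:density}
An $L$-porous set $E\subset\Z/p^n\Z$ has density at most
$2^{-\lfloor n/(5p^L)\rfloor}$.
\end{lem}

\begin{proof}
Since fibres and projections are $L$-porous, it suffices to treat $n=5p^L$. Let
$m_j$ be the proportion of balls of level $j$ that meet $E$. Exactly
$p^t(m_{t-1}-m_t)$ of the maximal balls disjoint from $E$ have level $t\ge1$. For
$j\le n-L$, each ball of level $j$ that meets $E$ contains such a maximal ball,
of level between $j+1$ and $j+L$. Hence
$$
m_j\le\sum_{i=1}^Lp^i(m_{j+i-1}-m_{j+i}).
$$
Summing over $j$ gives $(n-L+1)m_n\le2p^L$, so $m_n\le\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interp} for $d=1$]
Fix $\xi\in Y$, and write
$P(z)=\prod_{\eta\in Y\setminus\{\xi\}}(z-\zeta^\eta)=\sum_xP_xz^x$. Its
coefficients are algebraic integers, and $\sum_xP_xf(x)=c_\xi P(\zeta^\xi)$. Thus
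$v(c_\xi)\ge\min_xv(f(x))-v(P(\zeta^\xi))$. By Lemma~\ref{lem:density}, applied
in each ball $B_j(\xi)$,
\[
v(P(\zeta^\xi))\le\rho_0|Y|+\sum_{j=1}^{K-1}\frac{p^j}N\,|Y\cap B_j(\xi)|
\le2+10p^L<K/2.\qedhere
\]
\end{proof}

\subsection{A strict contraction on one block}

\begin{prop}\label{prop:block}
If $k+l\le d+1$, then $R_K^2\le1-|G_K|^{-N|G_K|}$.
\end{prop}

\begin{proof}
Fix $X\ne\varnothing$ and $Y$ as in the definition of $R_K$, and let
$T=(\zeta^{-x\cdot\xi})_{\xi\notin Y,\,x\in X}$. Suppose that $T$ is not
injective. Then its kernel contains a non-zero $f$ with values in $\Q(\zeta)$,
and we have
$$
f(x)=\sum_{\xi\in Y}c_\xi\zeta^{x\cdot\xi},\qquad
N^dc_{-\xi}=\sum_{x\in X}f(x)\zeta^{x\cdot\xi}.
$$
Proposition~\ref{prop:interp}, applied to each identity, gives
$$
\min v(c)>\min v(f)-(k-\tfrac12)K,\qquad
\min v(f)>\min v(c)+dK-(l-\tfrac12)K.
$$
Adding these gives $k+l>d+1$, a contradiction.

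Thus $\det T^*T$ is a non-zero algebraic integer, and the product of its Galois
conjugates has modulus at least one. Each conjugate of $T$ is a submatrix of the
Fourier matrix, so each conjugate of $T^*T$ has its eigenvalues in $[0,|G_K|]$.
There are at most $N|G_K|$ of these eigenvalues in total. It follows that every
eigenvalue of $|G_K|^{-1}T^*T$ is at least $|G_K|^{-N|G_K|}$. Since
$\|\one_Y\F_Kf\|_2^2=\|f\|_2^2-|G_K|^{-1}\|Tf\|_2^2$ for $f$ supported on $X$,
the result follows.
\end{proof}

\subsection{Completion of the proof}

Put $\delta=|G_K|^{-N|G_K|}$. Lemma~\ref{lem:submult} and
Proposition~\ref{prop:block} give
$$
R_n\le R_K^{\lfloor n/K\rfloor}\le2\exp\bigl(-\delta n/(2K)\bigr).
$$
As $\delta/(2K\log p)\ge\exp(-|G_K|^3)$, this proves Theorem~\ref{thm:finite}.

\section{Proof of Proposition~\ref{prop:interp} in higher dimensions}
\label{sec:interp}

Multiplying by a power of $\pi$, we assume that $\min_xv(f(x))=0$. We fix the
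parameters
\begin{gather*}
m=100Lp^{Ld},\qquad K=20dm^3,\qquad J=K-m^3,\qquad q=p^{K-J},\\
\kappa=\frac1{8L},\qquad M=16L(p-1)p^{3Ld},\qquad \eps=\frac{2(d+2)KM}q.
\end{gather*}
Here $M$ is a common denominator and $\eps$ is an error term. We have
$m\ge\max(200,d+2)$ and $\eps\le40m^92^{-m^3}$.

We will regard $f$ as a functional on polynomials and study its logarithmic norm
$a(s)$ on shrinking neighbourhoods $U(s)$ of the roots of unity. This function is
convex up to $\eps$. The holes of $Y$ force any excess of its slope over $k-1$ to
grow geometrically, and since the slope is bounded, the excess must be small.

\subsection{Norms of functionals}

Let $F$ be obtained from $\Q(\zeta)$ by adjoining indeterminates $\gamma_{is}$
for $1\le i<k$ and $1\le s\le d$. Extend $v$ to $F$ by the Gauss valuation, which
assigns to a polynomial the least valuation of its coefficients. The valuation
ring $\cO$ is discrete with uniformizer $\pi$, and the $\gamma_{is}$ remain
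algebraically independent in its residue field. A \emph{point} is a tuple
$z=(z_1,\dots,z_d)$ with all $v(z_s)\ge0$, taken in any extension of $F$ with a
real valuation extending $v$.

For $g\in F[z]$, put
$$
\mu(g)=\sum_{\xi\in Y}c_\xi\,g(\zeta^\xi),\qquad
\zeta^\xi=(\zeta^{\xi_1},\dots,\zeta^{\xi_d}).
$$
Thus $\mu(z^x)=f(x)$, and $\mu$ vanishes on the ideal generated by the
$z_s^N-1$. For a ball $B\subset G_K$, let $\mu_B$ be the part of the sum with
$\xi\in B$. For a set $U$ of points, define
$$
a_\mu(U)=\sup\{t-v(\mu(g)):\ t\in\mathbb R,\ g\in F[z],\ v(g)\ge t\text{ on }U\},
$$
and define $a_{\mu_B}(U)$ in the same way. These quantities increase when $U$
shrinks.

We use two results about the integral closure $\overline I$ of a non-zero proper
ideal $I\subset\cO[z]$. The ring $\cO[z]$ is a regular Noetherian domain of
dimension $d+1$.

\begin{thm}[Rees; Lipman--Sathaye]\label{thm:BS}
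\textup{(a)} There are finitely many discrete valuations $w$ of $F(z)$,
non-negative on $\cO[z]$ and positive on $I$, such that for every $n$ an element
$g\in\cO[z]$ lies in $\overline{I^n}$ if and only if $w(g)\ge n\,w(I)$ for all of
them.

\textup{(b)} We have $\overline{I^{n+d+1}}\subset I^n$ for every $n\ge1$.
\end{thm}

Part (a) is the existence of Rees valuations~\cite[Chapter~10]{HS}. Part (b) is
the Brian\c con--Skoda theorem for regular rings~\cite{LS}; see
also~\cite[Chapter~13]{HS}.

Call a function on points \emph{admissible} if it is a finite minimum of
functions
\begin{equation}\label{eq:adm}
\psi_i(z)=\frac qM\,v(P_i(z))-t_i,\qquad
P_i\in\cO[z],\quad t_i\in M^{-1}\Z,\quad t_i\le2K.
\end{equation}

\begin{lem}\label{lem:expand}
Let $\psi_1,\dots,\psi_r$ be as in \eqref{eq:adm}. Suppose that $v(g)\ge t$ on
$V=\{\min_i\psi_i\ge0\}$. Then $g$ is a finite sum of terms $Q\prod_iP_i^{n_i}$,
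where the coefficients of $Q\in F[z]$ have valuation at least
$t-\eps-(M/q)\sum_in_it_i$.
\end{lem}

\begin{proof}
Put $H=2KM/q$. Scaling $g$, we may assume that $0\le t<v(\pi)\le H$. Since
$q^{-1}\Z\subset v(F^\times)$, we can choose $\alpha_i\in\cO$ with
$v(\alpha_0)=H$ and $v(\alpha_i)=H-Mt_i/q$ for $i\ge1$. Let $I$ be generated by
$\alpha_0$ and the $\alpha_iP_i$.

We claim that $\alpha_0^ng\in I^{n-d-1}$ for large $n$. Certainly
$\alpha_0^ng\in\cO[z]$, so assume that $I$ is proper. Each valuation $w$ in
Theorem~\ref{thm:BS}(a) is positive on $\pi$. After rescaling, it extends $v$ and
so defines a point. If that point lies in $V$, then $w(I)=H$ and $w(g)\ge0$.
Otherwise $w(I)<H$. In either case $w(\alpha_0^ng)\ge n\,w(I)$ for large $n$, and
Theorem~\ref{thm:BS} gives the claim.

Therefore $\alpha_0^{d+1}g$ is an $\cO[z]$-linear combination of monomials in the
$\alpha_iP_i/\alpha_0$. As $\eps=(d+2)H$, the lemma follows.
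\end{proof}

\begin{lem}\label{lem:convex}
Let $\psi,\varphi$ be admissible, and put $U=\{\psi\ge0\}$ and
$V=U\cap\{\varphi\ge0\}$. Suppose that $\varphi\ge-\alpha$ on $U$ and
$\varphi\ge\alpha'$ on $U'\subset U$, where $\alpha,\alpha'>0$. Then
$$
a_\mu(V)\le\frac{\alpha'a_\mu(U)+\alpha\,a_\mu(U')}{\alpha+\alpha'}+\eps,
$$
and the same holds for each $\mu_B$.
\end{lem}

\begin{proof}
Suppose that $v(g)\ge t$ on $V$, and expand $g$ by Lemma~\ref{lem:expand}. Let
$g'$ be a term with $n$ factors coming from $\varphi$, and put $n'=nM/q$. Then
$v(g')\ge t-\eps-n'\alpha$ on $U$, and $v(g')\ge t-\eps+n'\alpha'$ on $U'$. Hence
$$
t-\eps-v(\mu(g'))\le\min\bigl(a_\mu(U)+n'\alpha,\ a_\mu(U')-n'\alpha'\bigr).
$$
Bound the minimum by the weighted average in which $n'$ cancels.
\end{proof}

\subsection{Distance to the roots of unity}

For $v(w)\ge0$, let $r(w)=\max_bv(w-\zeta^b)$, and let $b_0$ attain the maximum.
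Let $\lambda$ be the continuous function on $[0,\infty)$ with $\lambda(0)=-c_0$,
with slope $N$ on $[0,\rho_0]$, and with slope $N/p^i$ on $[\rho_{i-1},\rho_i]$
for $i\ge1$. Then $\lambda(\rho_i)=i$ for $i\ge-1$; we put
$\lambda(\infty)=\infty$. For a weight $\omega\ge0$ on $\Z/p^J\Z$, put
$$
\tau_\omega(w)=q\sum_{0\le b<p^J}\omega(b)\,v(w-\zeta^b)-c_0.
$$
For $\omega=1$ we write $\tau$, so that
$$
\tau(w)=q\,v(A(w))-c_0,\qquad A(w)=\prod_{0\le b<p^J}(w-\zeta^b).
$$
We also write $\bar\tau=\min(\tau,J)$.

\begin{lem}\label{lem:tau}
\textup{(a)} We have
$\bar\tau(w)=\min(\lambda(r(w)),J)=\min(v(w^N-1)-c_0,J)$.

\textup{(b)} Let $1\le i\le J$. Suppose that $\omega$ depends only on $b$ modulo
$p^i$ and has mean one on every class modulo $p^{i-1}$. Then
$$
\tau_\omega(w)\ge\bar\tau(w)+(\omega(b_0)-1)\bigl(\bar\tau(w)-i+1\bigr)_+,
$$
with equality if $\tau(w)<J$.
\end{lem}

\begin{proof}
By the choice of $b_0$, we have
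$v(w-\zeta^b)=\min(r(w),v(\zeta^b-\zeta^{b_0}))$. Consequently
$$
\tau_\omega(w)+c_0=\int_0^{r(w)}q\sum_{0\le b<p^J}\omega(b)\,
\one\bigl[v(\zeta^b-\zeta^{b_0})>x\bigr]\,dx.
$$
For $\rho_{j-1}<x<\rho_j$ with $1\le j\le J$, the integrand is $\lambda'(x)$
times the mean of $\omega$ on the class of $b_0$ modulo $p^j$. For $x<\rho_0$ the
same holds with $j=0$, and for $x>\rho_J$ the integrand is non-negative. This
gives (b) and the first equality in (a). The same computation with $K$ in place
of $J$ gives the second equality.
\end{proof}

For a point $z$, put $\tau_*(z)=\min_s\tau(z_s)$. Part (a) implies that
$\bar\tau(z^\theta)\ge\min(\tau_*(z),J)$ for every monomial $z^\theta$. Define
$$
\Lambda_i(z)=\sum_{s=1}^d\gamma_{is}A(z_s)\quad(1\le i<k),\qquad
\Psi(z)=\min_iq\,v(\Lambda_i(z))-c_0.
$$
Thus $\Psi\ge\tau_*$, and $\Psi=\infty$ if $k=1$.

\begin{lem}\label{lem:frob}
We have $\Lambda_i^q=\sum_s\gamma_{is}^q(z_s^N-1)+\Delta_i$, where
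$$
v(\Delta_i(z))\ge\min(\tau_*(z),J-3)+c_0+\tfrac12.
$$
\end{lem}

\begin{proof}
The difference $\Lambda_i^q-\sum_s\gamma_{is}^qA(z_s)^q$ is $p$ times an integral
form of degree $q$ in the $A(z_s)$. Its valuation is therefore at least
$\tau_*+c_0+1$. It remains to compare $A(w)^q$ with
$w^N-1=\prod_{0\le b<p^J}(w^q-\zeta^{bq})$.

If $\tau(w)\le J-2$, then $q\,v(w-\zeta^b)\le q\rho_{J-2}\le\frac12$ for all $b$.
Since $w^q-\zeta^{bq}\equiv(w-\zeta^b)^q$ modulo $p$, we get
$v(A(w)^q-w^N+1)\ge\tau(w)+c_0+\frac12$. If $\tau(w)>J-2$, both $A(w)^q$ and
$w^N-1$ have valuation at least $J-2+c_0$.
\end{proof}

By a \emph{$k$-plane modulo $p^L$} we mean a subgroup $W\subset G_L$ generated by
$k$ vectors that are independent modulo $p$. Let $\Omega=\{1,\dots,p^L\}^d$, and
let $W^\perp$ be the set of $\theta\in\Omega$ with $\theta\cdot u\equiv0$ modulo
$p^L$ for all $u\in W$. The next lemma is the reason for introducing $\Psi$.

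\begin{lem}\label{lem:plane}
Suppose that $-1<\tau_*(z)\le J-L-3$ and $\Psi(z)>\tau_*(z)$. Then there is a
$k$-plane $W$ modulo $p^L$ such that $\tau(z^\theta)\le\tau_*(z)+L-1$ for all
$\theta\in\Omega\setminus W^\perp$.
\end{lem}

\begin{proof}
Among the numbers $z_s^N-1$, let $y$ have the least valuation. Then
$v(y)=\tau_*+c_0>1/(p-1)$. Let $y_s$ be the residue class of $(z_s^N-1)/y$. By
Lemma~\ref{lem:frob}, we have $\sum_s\gamma_{is}^qy_s=0$ for $1\le i<k$.

Let $r\ge1$ be the dimension of the $\mathbb F_p$-span of the $y_s$. Write the
vector $(y_s)$ as $\sum_{t=1}^r\beta_tx_t$, with independent vectors
$x_t\in\mathbb F_p^d$. The $(k-1)\times r$ matrix $(\sum_s\gamma_{is}^qx_{t,s})$
has algebraically independent entries and kills $(\beta_t)\ne0$. Hence $r\ge k$.

Consider the subgroup
$$
\Gamma=\{\theta\in\Z^d:v(z^{N\theta}-1)>v(y)+L-1\}.
$$
Recall that $v(w^p-1)=v(w-1)+1$ whenever $v(w-1)>1/(p-1)$. Also,
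$(z^{N\theta}-1)/y$ reduces to $\sum_s\theta_sy_s$. It follows that
$p^L\Z^d\subset\Gamma$, and that $p^{L-1}\theta\in\Gamma$ if and only if
$\sum_s\theta_sy_s=0$. Thus $\Z^d/\Gamma$ has $r$ cyclic summands of order $p^L$,
and it maps onto $(\Z/p^L\Z)^k$. Write this map as
$\theta\mapsto(\theta\cdot u_1,\dots,\theta\cdot u_k)$, and let $W$ be generated
by the $u_t$. If $\theta\notin W^\perp$, then $\theta\notin\Gamma$, and
Lemma~\ref{lem:tau}(a) gives the conclusion.
\end{proof}

\subsection{Neighbourhoods of the roots of unity}

Define
\begin{equation}\label{eq:Phi}
\Phi(z)=(1-\kappa)\tau_*(z)+\kappa p^{-Ld}\sum_{\theta\in\Omega}
\min\bigl(\tau(z^\theta),\tau_*(z)+L-1\bigr).
\end{equation}
Then $\min(\tau_*,J)\le\Phi\le\tau_*+\frac18$. For $x,y,s\in\frac18\Z$ not
exceeding $J$, put
$$
U(x,y)=\{\Phi\ge x,\ \Psi\ge y\},\qquad U(s)=U(s,s),\qquad a(s)=a_\mu(U(s)).
$$
A sum of minima is a minimum of sums, so $\Phi-x$ and $\Psi-y$ are admissible.
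(If $k=1$, we omit $\Psi$.) Every $U(x,y)$ contains all the points $\zeta^\xi$,
and Fourier inversion gives $v(c_\xi)\ge-dK$. Testing against monomials for the
lower bound, we obtain
\begin{equation}\label{eq:trivial}
0\le a(s)\le dK.
\end{equation}

\begin{lem}\label{lem:skoda}
For $s\le J-3$ we have $a_\mu(U(s,s+\frac14))\le a(s)+\frac{k-1}4+\eps$.
\end{lem}

\begin{proof}
Suppose that $v(g)\ge t$ on $U(s,s+\frac14)$. By Lemma~\ref{lem:expand}, $g$ is a
sum of terms $g'\prod_i\Lambda_i^{n_i}$ with
$$
v(g')\ge t-\eps-q^{-1}(s+\tfrac14+c_0)\sum_in_i\qquad\text{on }\{\Phi\ge s\}.
$$
Write $n_i=qn_i'+n_i''$ with $0\le n_i''<q$. Replacing $\Lambda_i^{qn_i'}$ by
$\Delta_i^{n_i'}$ does not change the value of $\mu$. On $U(s)$ we have
$\tau_*\ge s-\frac18$, so $v(\Delta_i)\ge s+\frac14+c_0$ by Lemma~\ref{lem:frob}.
We also have $q\,v(\Lambda_i)\ge s+c_0$ there. The new term therefore has
valuation at least $t-\eps-\sum_in_i''/(4q)\ge t-\eps-\frac{k-1}4$ on $U(s)$.
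\end{proof}

Now let $0\le j<J$ and $x\ge j-\frac34$. Put
$r_j=\lambda^{-1}(j-\frac78)=\frac{p+7}8\rho_{j-1}$, which lies strictly between
$\rho_{j-1}$ and $\rho_j$. On $U(x,y)$ we have $r(z_s)\ge r_j$ for all $s$. So
$U(x,y)$ is the disjoint union, over the balls $B=B_j(\eta)$, of the sets
$$
U_B(x,y)=U(x,y)\cap\{v(z_s-\zeta^{\eta_s})\ge r_j\text{ for all }s\}.
$$
Each new condition has the form $\psi_i\ge0$ in \eqref{eq:adm}, with
$P_i=(z_s-\zeta^{\eta_s})^{8(p-1)p^{J-j}}$ and $t_i=(p+7)/M$. We write $U_B(s)$
for $U_B(s,s)$.

\begin{lem}\label{lem:local}
In this situation, $a_\mu(U(x,y))=\max_Ba_{\mu_B}(U_B(x,y))$.
\end{lem}

\begin{proof}
The inequality $\le$ follows from $\mu=\sum_B\mu_B$. For the converse, let
$\ell_b$ be the Lagrange polynomials for the nodes $\zeta^b$, $0\le b<p^j$. If
$v(w-\zeta^b)\ge r_j$, then $v(\ell_b(w)-1)>0$. The sum
$\sum_{b'\ne b}v(\zeta^b-\zeta^{b'})$ does not depend on $b$. Hence, if
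$v(w-\zeta^{b'})\ge r_j$ with $b'\ne b$, then
$$
v(\ell_b(w))=v(w-\zeta^{b'})-v(\zeta^{b'}-\zeta^b)\ge r_j-\rho_{j-1}>0.
$$
For $B=B_j(\eta)$ with $0\le\eta_s<p^j$, put $E=\prod_s\ell_{\eta_s}(z_s)$. If
$v(g)\ge t$ on $U_B(x,y)$, then $v(gE^{p^n})\ge t$ on all of $U(x,y)$ for large
$n$. Moreover, $\mu(gE^{p^n})\to\mu_B(g)$ as $n\to\infty$. This gives
$t-v(\mu_B(g))\le a_\mu(U(x,y))$.
\end{proof}

\subsection{Using the holes}

Put $\Theta=\min(\Phi,\Psi)$. The following lemma is the only place in this
section where porosity is used.

\begin{lem}\label{lem:holes}
Let $0\le j\le J-2m$ and $B=B_j(\eta)$. There is a function $\Theta_B$ such that
$\Theta_B-(j-\frac14)$ is admissible and:
\begin{enumerate}
\item $\Theta_B\ge\min(\Theta,j)$ everywhere;
\item $\Theta_B\le\Theta$ at the points where $-\frac34\le\Theta\le j$;
\item $\Theta_B\ge j+m$ on $U_{B'}(j+m-\frac14,j+m)$, for every ball
$B'\subset B$ of level $j+m$ that meets $Y$.
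\end{enumerate}
\end{lem}

\begin{proof}
Fix a $k$-plane $W$ modulo $p^L$. By porosity, we can choose in each coset of $W$
one element $\xi\in G_L$ with $B_{j+L}(\eta+p^j\xi)\cap Y=\varnothing$. Let $g$
equal $1-p^{Lk}$ at the chosen elements and $1$ elsewhere, and expand
$$
g(\xi)=\sum_{\theta\in\Omega}g_\theta\,e(\theta\cdot\xi/p^L),
$$
with indices read modulo $p^L$. The mean of $|g|$ is at most $2$, so
$|g_\theta|\le2$. Since $g$ sums to zero on each coset of $W$, we have
$g_\theta=0$ for $\theta\in W^\perp$. For $b\in\Z/p^L\Z$, put
$$
h_\theta(b)=\frac1{2(p-1)p^{L-1}}\sum_{t\in(\Z/p^L\Z)^\times}
g_{t\theta}\,e(tb/p^L).
$$
Since Ramanujan sums are integers, $2(p-1)p^{L-1+Ld}h_\theta$ is integer-valued.
Also, $|h_\theta|\le1$, the function $h_\theta$ has mean zero on every class
modulo $p^{L-1}$, and $h_\theta=0$ for $\theta\in W^\perp$. Finally,
\begin{equation}\label{eq:radon}
\sum_{\theta\in\Omega}h_\theta(\theta\cdot\xi)=\tfrac12g(\xi).
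\end{equation}

Define a weight by $\omega_\theta(\theta\cdot\eta+p^jb)=1+h_\theta(b)$, with
$\omega_\theta=1$ on the other classes modulo $p^j$. Lemma~\ref{lem:tau}(b)
applies to it with $i=j+L$. Let $\Phi_W$ be obtained from \eqref{eq:Phi} by
replacing, for each $\theta\notin W^\perp$, the minimum in the sum by
$\tau_{\omega_\theta}(z^\theta)$. Set
$$
\Theta_B=\min\bigl(\Psi,\min_W\Phi_W\bigr).
$$
The choice of $M$ makes $\Theta_B-(j-\frac14)$ admissible.

(1) We have $\tau_{\omega_\theta}\ge\min(\tau,j+L-1)$. If $\tau_*\le j$, this
gives $\Phi_W\ge\Phi$ term by term. If $\tau_*>j$, every term is at least $j$,
and so $\Phi_W\ge j$.

(2) This is clear if $\Psi\le\Phi$. Otherwise
$-1<\tau_*\le\Phi=\Theta\le j$ and $\Psi>\tau_*$. Take $W$ from
Lemma~\ref{lem:plane}. For $\theta\notin W^\perp$ we have
$\tau(z^\theta)\le\tau_*+L-1\le j+L-1$, so
$\tau_{\omega_\theta}(z^\theta)=\tau(z^\theta)$. Hence $\Phi_W=\Phi$ at this
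point.

(3) Write $B'=B_{j+m}(\eta+p^j\xi)$, so that $g(\xi)=1$ for every $W$. At a point
of the given set we have $\Psi\ge j+m$ and $\tau_*\ge x:=j+m-\frac38$. A nearest
root $\zeta^{b_0}$ to $z^\theta$ has $b_0\equiv\theta\cdot(\eta+p^j\xi)$ modulo
$p^{j+m}$. The right side in Lemma~\ref{lem:tau}(b) is non-decreasing in
$\bar\tau$, so
$$
\tau_{\omega_\theta}(z^\theta)\ge x+h_\theta(\theta\cdot\xi)(x-j-L+1).
$$
The terms with $\theta\in W^\perp$ are at least $x$. By \eqref{eq:radon},
\[
\Phi_W\ge x+\tfrac12\kappa p^{-Ld}(m-L)\ge j+m.\qedhere
\]
\end{proof}

\subsection{Completion of the proof}

For $0\le j<J$, put
$$
b_j=a(j-\tfrac14),\qquad\sigma_j=2\bigl(a(j-\tfrac14)-a(j-\tfrac34)\bigr).
$$
By \eqref{eq:trivial}, $\sigma_j\le2dK$. For $0\le i<j$, apply
Lemma~\ref{lem:convex} with $U=U(i-\frac14)$, $\varphi=\Theta-(j-\frac34)$ and
$U'=U(j-\frac14)$. This gives
\begin{equation}\label{eq:plain}
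b_j-b_i\le(j-i)(\sigma_j+2\eps).
\end{equation}

Next let $j\le J-2m$, and let $B$ be a ball of level $j$ that meets $Y$. Apply
Lemma~\ref{lem:convex} to $\mu_B$ with $U=U_B(j-\frac34)$ and
$\varphi=\Theta_B-(j-\frac14)$, taking for $U'$ the union of the sets in
Lemma~\ref{lem:holes}(3). That lemma allows $\alpha=\frac12$ and
$\alpha'=m+\frac14$, and it shows that $V\subset U_B(j-\frac14)$. Since
$\mu_B=\sum_{B'}\mu_{B'}$, Lemmas~\ref{lem:local} and~\ref{lem:skoda} give
$$
a_{\mu_B}(U')\le a_\mu\bigl(U(j+m-\tfrac14,j+m)\bigr)
\le b_{j+m}+\tfrac{k-1}4+\eps.
$$
Taking the maximum over $B$ and using Lemma~\ref{lem:local} again, we find
$$
(m+\tfrac34)\,b_j\le(m+\tfrac14)\,a(j-\tfrac34)
+\tfrac12\bigl(b_{j+m}+\tfrac{k-1}4\bigr)+(m+\tfrac54)\eps.
$$
Equivalently,
$(m+\frac14)\sigma_j\le b_{j+m}-b_j+\frac{k-1}4+(2m+\frac52)\eps$. Together with
\eqref{eq:plain}, this yields
$$
\sigma_j-(k-1)\le\frac{4m}{4m+1}\bigl(\sigma_{j+m}-(k-1)\bigr)+5\eps.
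$$
We iterate this $m^2-1$ times, starting from $j_*=J-m^3$. By the bounds on $m$
and $\eps$,
$$
\sigma_{j_*}+2\eps\le k-1+2dK\exp(-m/5)+(20m+7)\eps\le k-1+\tfrac1{10}.
$$
Hence \eqref{eq:plain} gives
\begin{equation}\label{eq:growth}
b_{j_*}\le b_0+(k-1+\tfrac1{10})K.
\end{equation}

We claim that $b_0\le2d$. The set $U(-\frac14)$ contains the point
$z_s=1+\pi y_s$, where the $y_s$ are indeterminates with the Gauss valuation. So
if $v(g)\ge t$ on $U(-\frac14)$, the coefficients of $g$ as a polynomial in $y$
have valuation at least $t$. Divide $g$ by the monic polynomials
$\pi^{-N}(z_s^N-1)\in\cO[y_s]$. The remainder obeys the same bound and has degree
less than $N$ in each variable. Its coefficients as a polynomial in $z$ thus have
valuation at least $t-dN\rho_0\ge t-2d$. Since $v(\mu(z^x))\ge0$ for all $x$, the
claim follows.

Finally, let $\xi\in Y$ and $B=B_{j_*}(\xi)$. Orthogonality of characters gives
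$$
c_\xi=p^{-d(K-j_*)}\sum_{0\le x_1,\dots,x_d<p^{K-j_*}}
\zeta^{-x\cdot\xi}\mu_B(z^x),
$$
and $v(\mu_B(z^x))\ge-b_{j_*}$ by Lemma~\ref{lem:local}. Since $d(K-j_*)=K/10$,
we conclude from \eqref{eq:growth} that
$$
-v(c_\xi)\le2d+(k-1+\tfrac15)K<(k-\tfrac12)K.
$$
This proves Proposition~\ref{prop:interp}.

\section{Proof of Theorem~\ref{thm:examples}}

Let $d=1$ and $p^L\ge10^5$, and put
$$
w=\lfloor p^L/204\rfloor,\qquad T=p^w,\qquad D=50p^{w-L},\qquad\delta=\exp(-D).
$$
Then $w-L\ge p^L/250\ge L$, and so $T\le D^2\le\exp(D)$. We identify $G_n$ with
$\{0,\dots,p^n-1\}$ and number the base-$p$ digits from $0$. Let $X$ consist of
the $x$ that have no $L$ consecutive zeros among their $n$ digits. This set is
$L$-porous.

\subsection{A function with many vanishing moments}

\begin{lem}\label{lem:LLL}
There is a non-zero $f$ supported on $X$ such that
\begin{equation}\label{eq:moments}
\sum_{0\le t<T}t^if\bigl(a+p^j(t+Ts)\bigr)=0
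\end{equation}
whenever $0\le j\le n-w$, $0\le i<D$, $0\le a<p^j$ and $0\le s<p^{n-j-w}$.
\end{lem}

\begin{proof}
Regard $\ell^2(G_n)$ as $(\mathbb C^p)^{\otimes n}$, with one factor for each
digit. For $1\le m\le n$, put $m'=\max(0,m-w)$. The $m$-th constraint has two
parts. If $m\ge L$, then $f$ must vanish where the digits $m-L,\dots,m-1$ are all
zero. If $m\ge w$, then \eqref{eq:moments} must hold for $j=m-w$. This constraint
acts only on the factors $m',\dots,m-1$. There it imposes at most
$\gamma p^{m-m'}$ linear conditions, where $\gamma=p^{-L}+D/T=51p^{-L}$. Note
that $\gamma w\le\frac14$.

Let $V_m\subset(\mathbb C^p)^{\otimes m}$ be the space defined by the first $m$
constraints, and put $d_m=p^{-m}\dim V_m$, with $d_0=1$. Since
$$
V_{m-1}\otimes\mathbb C^p\subset V_{m'}\otimes(\mathbb C^p)^{\otimes(m-m')},
$$
the $m$-th constraint has rank at most $\gamma p^{m-m'}\dim V_{m'}$ on
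$V_{m-1}\otimes\mathbb C^p$. Therefore $d_m\ge d_{m-1}-\gamma d_{m'}$. It follows
by induction that $d_m\ge(1-2\gamma)d_{m-1}$, because the earlier cases give
$d_{m'}\le(1-2\gamma)^{-w}d_{m-1}\le2d_{m-1}$. In particular, $V_n\ne0$.
\end{proof}

\subsection{Choosing the frequency set}

Take $f$ from Lemma~\ref{lem:LLL} with $\|f\|_2=1$, and regard $|\F_nf|^2$ as a
probability measure on $G_n$. For $0\le j\le n-L$, let $E_j$ be the set of $\xi$
whose digits $n-j-L,\dots,n-j-1$ all vanish.

\begin{lem}\label{lem:rare}
If $j\le n-w$, then $E_j$ has probability at most $\delta$.
\end{lem}

\begin{proof}
Put $f_a(b)=f(a+p^jb)$. By \eqref{eq:factor} and the unitarity of $\F_j$, the
probability of $E_j$ is
$$
\sum_{0\le a<p^j}\ \sum_{0\le\eta<p^{n-j-L}}|\F_{n-j}f_a(\eta)|^2.
$$
With $\theta=\eta/p^{n-j}$, we have
$$
\F_{n-j}f_a(\eta)=\sum_{0\le t<T}e(-t\theta)S_t(\eta),\qquad
S_t(\eta)=p^{-(n-j)/2}\sum_sf_a(t+Ts)e(-Ts\theta).
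$$
By \eqref{eq:moments}, we may subtract from $e(-t\theta)$ its Taylor polynomial
in $t$ of degree $D-1$. For $0\le\theta<p^{-L}$, the remainder has modulus at
most
$$
\frac{(2\pi Tp^{-L})^D}{D!}\le\Bigl(\frac{2\pi\exp(1)}{50}\Bigr)^D\le\delta.
$$
Cauchy--Schwarz gives
$|\F_{n-j}f_a(\eta)|^2\le T\delta^2\sum_t|S_t(\eta)|^2$ for these $\eta$. By
Parseval's identity, the sum of $|S_t(\eta)|^2$ over all $t$ and all
$\eta\in G_{n-j}$ is $\|f_a\|_2^2$. Summing over $a$ and using $T\delta\le1$
proves the lemma.
\end{proof}

\subsection{Completion of the proof}

For $S\subset\{0,\dots,n-L\}$, let $Y_S$ be the set of $\xi$ that lie in $E_j$
exactly when $j\in S$. Every $Y_S$ is $L$-porous. Indeed, in a ball of level $i$
we obtain a hole by choosing the next $L$ digits to be all zero if
$n-L-i\notin S$, and not all zero otherwise.

By Lemma~\ref{lem:rare}, the expected number of sets $E_j$ containing $\xi$ is at
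most $\delta n+w$, which is at most $2\delta n$ for large $n$. By Markov's
inequality, the sets $Y_S$ with $|S|\le4\delta n$ have total probability at least
$\frac12$. The number of such $S$ is at most
$(\exp(1)/(4\delta))^{4\delta n}\le\exp(4\delta Dn)$. Hence one of them satisfies
$$
R_n^2\ge\|\one_{Y_S}\F_nf\|_2^2\ge\tfrac12\exp(-4\delta Dn).
$$
Since $2\delta D/\log p\le\exp(-D/50)\le\exp(-p^{p^L/250})$, this proves
Theorem~\ref{thm:examples}.

\begin{thebibliography}{OSW12}

\bibitem[AKS12]{AKS} A.~Ambainis, J.~Kempe and O.~Sattath, \emph{A quantum
Lov\'asz local lemma}, J. ACM 59 (2012).

\bibitem[BF26]{BF} V.~Badalucco and L.~Franchi, \emph{Fractal uncertainty
principle over $\Q_p$}, arXiv:2607.11534.

\bibitem[BD18]{BD} J.~Bourgain and S.~Dyatlov, \emph{Spectral gaps without the
pressure condition}, Ann. of Math. 187 (2018), 825--867.

\bibitem[Coh]{CoP} A.~Cohen, \emph{Fractal uncertainty principle over the
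$p$-adics}, note, \url{https://cims.nyu.edu/~ac6074/FUP_padic.pdf}.

\bibitem[Coh25a]{CoD} A.~Cohen, \emph{Fractal uncertainty for discrete
two-dimensional Cantor sets}, Anal. PDE 18 (2025).

\bibitem[Coh25b]{CoH} A.~Cohen, \emph{Fractal uncertainty in higher dimensions},
Ann. of Math. 202 (2025); arXiv:2305.05022.

\bibitem[Dya19]{Dy} S.~Dyatlov, \emph{An introduction to fractal uncertainty
principle}, J. Math. Phys. 60 (2019).

\bibitem[DJ17]{DJ} S.~Dyatlov and L.~Jin, \emph{Resonances for open quantum maps
and a fractal uncertainty principle}, Comm. Math. Phys. 354 (2017), 269--316.

\bibitem[HS06]{HS} C.~Huneke and I.~Swanson, \emph{Integral closure of ideals,
rings, and modules}, Cambridge University Press, 2006.

\bibitem[JZZ26]{JZZ} L.~Jin, A.~Zhang and H.~Zhang, \emph{Quantitative FUP and
spectral gap for quasi-Fuchsian group}, arXiv:2601.19663.

\bibitem[JZ20]{JZ} L.~Jin and R.~Zhang, \emph{Fractal uncertainty principle with
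explicit exponent}, Math. Ann. 376 (2020); arXiv:1710.00250.

\bibitem[LZ26]{LZ} Z.~Li and H.~Zhang, \emph{Discrete FUP for Cantor sets in
higher dimension}, arXiv:2612.01951.

\bibitem[LS81]{LS} J.~Lipman and A.~Sathaye, \emph{Jacobian ideals and a theorem
of Brian\c con--Skoda}, Michigan Math. J. 28 (1981), 199--222.

\bibitem[OSW12]{OSW} B.~Osgood, A.~Siripuram and W.~Wu, \emph{Discrete sampling
and interpolation: universal sampling sets for discrete bandlimited spaces}, IEEE
Trans. Inform. Theory 58 (2012); arXiv:1204.0992.

\bibitem[Tao05]{Tao} T.~Tao, \emph{An uncertainty principle for cyclic groups of
prime order}, Math. Res. Lett. 12 (2005), 121--127.

\end{thebibliography}

\end{document}
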